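\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{os}[thm]{Remark}
\newtheorem{es}[thm]{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\cd}{cd}
\def\kk{\Bbbk}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\aa{\mathfrak a}
\def\mm{\mathfrak m}
\def\nn{\mathfrak n}
\def\pp{\mathfrak p}
\def\qq{\mathfrak q}
\def\O{\mathcal O}
\def\G{\mathcal G}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\LL{\mathcal L}

\begin{document}

\title{Totally invariant and monomial ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

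\begin{abstract}
Let $f$ be an endomorphism of a projective space over an algebraically closed field $\kk$, given by forms of degree $q\geq 2$. A closed subset $X$ is totally invariant if $f^{-1}(X)=X$. The linearity conjecture predicts that, over $\CC$, the irreducible components of such a set are linear subspaces. We prove this in every dimension and codimension, assuming only that $q\neq 0$ in $\kk$. More precisely, there is one system of coordinates in which all the totally invariant sets are defined by square-free monomials. We also show that, for a polarized endomorphism of any smooth complex projective variety, totally invariant subvarieties have smooth normalization and totally invariant divisors have normal crossings.
\end{abstract}

\maketitle

\section{Introduction}

In their work on complex dynamics in several variables \cite{FS}, Forn\ae ss and Sibony studied the algebraic sets $X$ such that $f^{-1}(X)=X$, where $f$ is a non-invertible endomorphism of a complex projective space. These sets are called \emph{totally invariant}. They are the obstruction to equidistribution: the iterated preimages of a point equidistribute to the measure of maximal entropy exactly when the point lies on no proper totally invariant set (Briend and Duval \cite{BD}, Dinh and Sibony \cite{DS}). The \emph{linearity conjecture} says that every irreducible totally invariant subvariety is a linear subspace, see \cite{Ho}.

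Let us recall what is known. The conjecture holds in $\PP^2$ and for smooth hypersurfaces, by \cite{FS} and Cerveau and Lins Neto \cite{CL} (see also Beauville \cite{Be}). The general statement appears in \cite{BCS}, but the proof given there is incomplete. H\"oring \cite{Ho}, building on Nakayama and Zhang \cite{NZ}, settled the case of surfaces in $\PP^3$, and Mabed \cite{Ma} that of hypersurfaces with isolated singularities. We know of no proof for arbitrary hypersurfaces, nor in higher codimension. A related problem is to count the totally invariant subvarieties: Amerik and Campana \cite{AC} showed that an endomorphism of $\PP^2$ has at most nine totally invariant points. For polarized endomorphisms of other smooth varieties, a totally invariant divisor is known to give a log canonical pair, by Broustet and H\"oring \cite{BrH}.

Algebraically, $f$ is an endomorphism $\phi$ of a polynomial ring $R$, and a radical ideal $\aa$ is totally invariant when $\phi(\aa)R$ has radical $\aa$. Our starting point is the paper \cite{Va} of Varbaro. He observed that endomorphisms which turn an ideal into thickenings of it can take the place of Frobenius in the theorem of Peskine and Szpiro \cite{PS}, in any characteristic (\cite[Lemma 2.1]{Va}, see also Singh and Walther \cite{SW}). He then obtained cohomological information from a map which is defined on any non-reduced structure, and whose composition with the reduction is under control (\cite[Theorem 3.5, Proposition 3.8]{Va}). Our thickening is $R/\phi(\aa)R$. We use the trace of differential forms, which loosely resembles Varbaro's map from the constant sheaf: it exists on this thickening by flatness and factors through its reduction (Proposition \ref{trace}).

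It follows that the differential forms of $R$, restricted to a totally invariant subvariety, form a module with no local cohomology in positive degrees. To get vanishing from a splitting is an argument of Hochster and Roberts \cite{HR}, and Kawakami and Totaro \cite{KT} used the trace of forms in this way to prove Bott vanishing. The new point is to keep only the forms which come from the ambient space. The $j$-forms then live in degrees at least $j$, and this is barely compatible with the vanishing (Lemma \ref{split}).

We prove the linearity conjecture in Theorem \ref{linear}, over any algebraically closed field in which the degree $q$ of $f$ is not zero. The main result of the paper, Theorem \ref{main}, is stronger: in suitable coordinates, all the sets which are totally invariant under some iterate of $f$ are unions of coordinate subspaces. This gives the optimal bound for their number in each dimension, see Corollary \ref{count}. The assumption on $q$ cannot be dropped, even for separable maps, see Example \ref{wild}. In the last section we treat polarized endomorphisms of arbitrary smooth complex projective varieties. We show in Theorem \ref{smooth} that a totally invariant subvariety has smooth normalization, and that a totally invariant divisor has normal crossings.

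\section{Modules with small regularity}

In this section and in the next one, $\kk$ is an algebraically closed field, $R=\kk[x_1,\ldots,x_n]$ and $\mm=(x_1,\ldots,x_n)$. We fix an integer $q\geq2$ which is not zero in $\kk$, and a $\kk$-algebra endomorphism $\phi$ of $R$ such that $\phi(x_1),\ldots,\phi(x_n)$ are forms of degree $q$ generating an $\mm$-primary ideal. Thus $R$ is a free $\phi(R)$-module of rank $q^n$, with a homogeneous basis. We write $F$ and $f$ for the induced endomorphisms of $\kk^n$ and $\PP^{n-1}$. A radical homogeneous ideal $\aa$ is \emph{totally invariant} if $\sqrt{\phi(\aa)R}=\aa$.

Given a finitely generated graded $R$-module $M$, let $M^\phi$ be the graded module with $(M^\phi)_l=M_{ql}$, on which $R$ acts through $\phi$. We call $M$ \emph{split} if it is isomorphic to a graded direct summand of $M^\phi$. The second part of the next lemma says that certain split modules are Ulrich modules, compare \cite{ES}. The count of roots in its proof is that of Kobayashi and Ochiai \cite{KO}.

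\begin{lem}\label{split}
Let $j\geq 1$, and let $M\neq0$ be a split module with $M_l=0$ for all $l<j$. Then:
\begin{enumerate}
\item $\dim M\geq j$.
\item If $\dim M=j$ and $M$ has multiplicity $e$, then $\dim_\kk H^j_\mm(M)_0=e$.
\end{enumerate}
\end{lem}
\begin{proof}
Local cohomology depends only on the radical, so it can be computed with the \v{C}ech complex on $\phi(x_1),\ldots,\phi(x_n)$. This gives $H^i_\mm(M^\phi)_l\cong H^i_\mm(M)_{ql}$. Hence $H^i_\mm(M)_l$ embeds in $H^i_\mm(M)_{q^rl}$ for every $r$, and therefore
\begin{equation}\label{van}
H^i_\mm(M)_l=0\qquad\forall\ i\geq0,\ l>0.
\end{equation}
By the Grothendieck--Serre formula \cite[Theorem 4.4.3]{BH}, the Hilbert function of $M$ agrees with its Hilbert polynomial $P$ at all positive integers. So $P$ is not zero and vanishes at $1,\ldots,j-1$. Since $\deg P=\dim M-1$, we get (1).

If $\dim M=j$, then $P(l)=e\binom{l-1}{j-1}$, so that $\dim_\kk M_j=e$. Let $B\subseteq R$ be a polynomial ring on $j$ linear forms over which $M$ is finite. The rank of $M$ over $B$ is $e$. By \eqref{van}, the Castelnuovo--Mumford regularity of the $B$-module $M$ is at most $j$, so it is generated by $M_j$. We get a surjection $B(-j)^e\to M$, which is an isomorphism because the ranks agree. This proves (2).
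\end{proof}

Set $\Omega^j=\Omega^j_{R/\kk}$, graded by $\deg dx_i=1$. This module is zero in degrees less than $j$.

\begin{cor}\label{nosmall}
Let $j\geq 1$, and let $M$ be a split graded quotient of $\Omega^j$. Then $M$ has no nonzero submodule of dimension less than $j$.
\end{cor}
\begin{proof}
Let $\Gamma(M)$ be the largest submodule of dimension less than $j$. It is graded, and $\Gamma$ commutes with direct sums. Since $\phi$ is finite, $\Gamma(M^\phi)=\Gamma(M)^\phi$. So $\Gamma(M)$ is split, and it is zero by Lemma \ref{split}.
\end{proof}

To produce split quotients of $\Omega^j$ we need the trace of differential forms. Its construction through Hochschild homology is known, see H\"ubl \cite{Hu}. We recall it because it makes the behaviour on non-reduced fibres transparent. All differentials are taken over $\kk$. For a prime $\pp$ with residue field $\kappa(\pp)$, we denote by $\eta|_\pp$ the image of a form $\eta$ in $\Omega^j_{\kappa(\pp)}$.

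\begin{prop}\label{trace}
Let $S\subseteq T$ be localizations of smooth $\kk$-algebras, with $T$ free of finite rank over $S$. There are $S$-linear maps $\Tr_{T/S}:\Omega^j_T\to\Omega^j_S$, equal to the usual trace $\tr$ for $j=0$, such that:
\begin{enumerate}
\item $\Tr_{T/S}(t\xi)=\tr(t)\xi$ for all $t\in T$ and $\xi\in\Omega^j_S$.
\item For every prime $\pp$ of $S$ and every $\eta\in\Omega^j_T$,
\[\Tr_{T/S}(\eta)|_\pp=\sum_{\qq\cap S=\pp}\ell_\qq\,\Tr_{\kappa(\qq)/\kappa(\pp)}(\eta|_\qq),\]
where $\ell_\qq$ is the length of $T_\qq/\pp T_\qq$.
\item The trace $\Tr:\Omega^j\to\Omega^j$ of the extension $\phi:R\to R$ sends $(\Omega^j)_{ql}$ to $(\Omega^j)_l$.
\end{enumerate}
\end{prop}
\begin{proof}
We use three facts on Hochschild homology over $\kk$ \cite[\S\S1.2, 3.4, 4.1]{Lo}. First, if $A$ is a localization of a smooth algebra, for instance a finitely generated field over $\kk$, then antisymmetrization is a natural $A$-linear isomorphism $\Omega^j_A\cong HH_j(A)$. Second, the formula
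\begin{equation}\label{dennis}
a^0\otimes\cdots\otimes a^j\longmapsto\sum_{i_0,\ldots,i_j} a^0_{i_0i_1}\otimes a^1_{i_1i_2}\otimes\cdots\otimes a^j_{i_ji_0}
\end{equation}
defines a chain map from the Hochschild complex of a matrix algebra $\mathrm{Mat}(A)$ to that of $A$. Third, inner automorphisms act trivially on Hochschild homology.

A basis of $T$ over $S$ gives the regular representation $\rho:T\to\mathrm{Mat}(S)$. Define $\Tr_{T/S}$ as the composition
\[\Omega^j_T\cong HH_j(T)\longrightarrow HH_j(\mathrm{Mat}(S))\longrightarrow HH_j(S)\cong\Omega^j_S.\]
It does not depend on the basis, by the third fact. The elements of $S$ go to scalar matrices, so \eqref{dennis} gives $S$-linearity and (1).

For (3), take a homogeneous basis $(b_i)$. If $h$ is homogeneous, the entry $\rho(h)_{ii'}$ is zero or has degree $(\deg h+\deg b_{i'}-\deg b_i)/q$. The degrees of the $b_i$ cancel in each term of \eqref{dennis}.

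For (2), note that the image of $\rho$ in $\mathrm{Mat}(\kappa(\pp))$ describes the action of $T$ on the fibre $T\otimes_S\kappa(\pp)$. Change the basis of this fibre to one adapted to a composition series of it as a module over itself. The matrices become block triangular. The diagonal blocks are the regular representations of the fields $\kappa(\qq)$ over $\kappa(\pp)$, each repeated $\ell_\qq$ times. For block triangular matrices, only the terms of \eqref{dennis} whose indices all lie in one block survive. This is (2).
\end{proof}

Call a graded submodule $K\subseteq\Omega^j$ \emph{stable} if $\phi^*K\subseteq K$ and $\Tr(K)\subseteq K$. Sums and intersections of stable submodules are stable. For a homogeneous prime $\pp$, consider the graded submodule
\[K^j_\pp=\{\eta\in\Omega^j:\eta|_\pp=0\}.\]

\begin{cor}\label{stable}
If $K\subseteq\Omega^j$ is stable, then $\Omega^j/K$ is split. If $\pp$ is a totally invariant prime, then $K^j_\pp$ is stable.
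\end{cor}
\begin{proof}
By Proposition \ref{trace} we have $\Tr\circ\phi^*=q^n$, which is a unit. So $\phi^*$ and $q^{-n}\Tr$ exhibit $\Omega^j/K$ as a summand of $(\Omega^j/K)^\phi$.

If $\pp$ is totally invariant, then $\phi^{-1}(\pp)=\pp$ because $F$ is surjective. So $\phi$ induces an endomorphism of $\kappa(\pp)$, and $\phi^*K^j_\pp\subseteq K^j_\pp$. A prime lying over $\pp$ contains $\sqrt{\phi(\pp)R}=\pp$, so it equals $\pp$ by incomparability. Hence $\Tr(K^j_\pp)\subseteq K^j_\pp$ by Proposition \ref{trace} (2).
\end{proof}

In \cite[Lemma 2.1]{Va} the thickenings are required to be cofinal with the powers of the ideal. Total invariance is a weaker condition, as an example of a well-known kind shows.

\begin{es}
Let $n=3$ and let $\phi$ send $x_1,x_2,x_3$ to $x_1x_3^{q-1}+x_2^q,\ x_1^q,\ x_3^q$. The ideal $\aa=(x_1,x_2)$ is totally invariant. However $\phi^r(x_1)\equiv x_1x_3^{q^r-1}$ modulo $\aa^2$, so no ideal $\phi^r(\aa)R$ is contained in $\aa^2$.
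\end{es}

\section{The projective space}

We will often replace $f$ by an iterate, which preserves all our assumptions. Let $X$ be a totally invariant closed set. Then $f(X)=X$, so $f$ permutes the irreducible components of $X$, and an iterate fixes them all. By flatness, each component of the preimage of an irreducible set maps onto that set. It follows that the components of $X$ are totally invariant under this iterate. The same argument applies to a finite surjective endomorphism of any smooth variety.

Lemma \ref{split} computes a multiplicity as the dimension of a space of local cohomology. The following proposition bounds that dimension.

\begin{prop}\label{rankone}
Let $\pp$ be a totally invariant prime with $d=\dim R/\pp\geq2$. If $M$ is a split module which is torsion-free of rank one over $R/\pp$, then $\dim_\kk H^d_\mm(M)_0\leq1$.
\end{prop}
\begin{proof}
Let $X=\Proj R/\pp$, let $g=f|_X$, and let $\M$ be the sheaf on $X$ associated to $M$. The sheaf associated to $M^\phi$ is $g_*\M$, so there is a surjection $\tau:g_*\M\to\M$. The dualizing sheaf $\omega$ of $X$ is torsion-free of rank one, and the space
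\[W=\Hom(\M,\omega)\]
is dual to $H^{d-1}(X,\M)\cong H^d_\mm(M)_0$. We may assume $W\neq0$.

We have $H^{d-1}(X,\M)=H^{d-1}(X,g_*\M)$, and the same holds for any coherent sheaf. By duality there is therefore a map $t:g_*\omega\to\omega$ such that $u\mapsto t\circ g_*u$ is an isomorphism from $W$ to $\Hom(g_*\M,\omega)$. Define a $\kk$-linear map $\theta:W\to W$ by
\[t\circ g_*\theta(u)=u\circ\tau.\]
It is injective because $\tau$ is surjective. So it has an eigenvector $u$, with eigenvalue $\lambda\neq0$.

Every element of $W$ has the form $hu$ with $h\in\kk(X)$. Let $H\subseteq\kk(X)$ be the space of such functions $h$. If $h\in H$, then at the generic point we have
\[t\circ g_*\theta(hu)=h\cdot(u\circ\tau)=t\circ g_*\bigl((g^*h)\,\theta(u)\bigr).\]
There, the difference $\theta(hu)-(g^*h)\theta(u)$ is a linear map between one-dimensional $\kk(X)$-vector spaces. It is not surjective, since $t\neq0$ kills its image, so it is zero. Thus $\theta(hu)=\lambda(g^*h)u$, and $g^*H\subseteq H$.

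Since $H$ has finite dimension, the polar divisors of its elements on the normalization of $X$ have bounded degree. On the other hand $g^*\O(1)\cong\O(q)$ and $\deg g=q^{d-1}$. By the projection formula, $g^*$ multiplies the degree of a divisor by $q$. So the elements of $H$ have no poles, that is $H=\kk$.
\end{proof}

\begin{thm}\label{linear}
Every totally invariant prime ideal of $R$ is generated by linear forms. Equivalently, every irreducible closed $X\subseteq\PP^{n-1}$ with $f^{-1}(X)=X$ is a linear subspace.
\end{thm}
\begin{proof}
Let $\pp$ be such a prime, $d=\dim R/\pp$, and let $e$ be the multiplicity of $R/\pp$. We may assume $d\geq2$. The module $M=\Omega^d/K^d_\pp$ is the image of $\Omega^d$ in $\Omega^d_{\kappa(\pp)}$, which has dimension one over $\kappa(\pp)$. So $M$ is torsion-free of rank one over $R/\pp$, and it has dimension $d$ and multiplicity $e$. It is zero in degrees less than $d$, and it is split by Corollary \ref{stable}. Lemma \ref{split} and Proposition \ref{rankone} give
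\[e=\dim_\kk H^d_\mm(M)_0\leq1,\]
and a projective variety of degree one is a linear subspace.
\end{proof}

It remains to understand the mutual position of these subspaces. For a linear subspace $L$ of $V=\kk^n$, write $K^j_L$ for the module of $j$-forms whose restriction to $L$ is zero. Call a basis of $V$ \emph{adapted} to a family of subspaces if each member of the family is spanned by a subset of the basis.

\begin{prop}\label{basis}
Every finite family $\LL$ of linear subspaces $L\subseteq V$ with $F^{-1}(L)=L$ has an adapted basis.
\end{prop}
\begin{proof}
We may assume that $\LL$ contains $V$ and is closed under intersection, and we argue by induction on the cardinality of such a family. Below, $L$ and $L'$ range over $\LL$. We claim that
\begin{equation}\label{distr}
L\cap\sum_{L'\not\supseteq L}L'=\sum_{L'\subsetneq L}L'\qquad\forall\ L\in\LL.
\end{equation}
This is enough. Indeed, choose for each $L$ a complement $C_L$ of the right-hand side in $L$. Then $L=\sum_{L'\subseteq L}C_{L'}$ for all $L$. Given a relation $\sum c_L=0$ with $c_L\in C_L$ not all zero, take $L$ maximal such that $c_L\neq0$. Then $c_L$ lies in the left-hand side of \eqref{distr}, a contradiction. So $V=\bigoplus C_L$, and a union of bases of the $C_L$ is adapted.

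Let $\Lambda$ be the smallest member of $\LL$. For $L=\Lambda$ both sides of \eqref{distr} are zero, so fix $L\neq\Lambda$. Let $y$ be a linear form vanishing on all $L'\subsetneq L$. It suffices to write $y=y_1+y_2$, where $y_1$ vanishes on $L$ and $y_2$ vanishes on all $L'\not\supseteq L$. Let $z_1,\ldots,z_i$ be linear forms which restrict to coordinates on $\Lambda$. Set $j=i+1$ and
\[\eta=dy\wedge dz_1\wedge\cdots\wedge dz_i,\qquad K=K^j_L+\bigcap_{L'\not\supseteq L}K^j_{L'}.\]
By Corollary \ref{stable}, the module $\Omega^j/K$ is split.

We show that $\eta$ belongs to the localization of $K$ at every point $v\in V\setminus\Lambda$. If $v\notin L'$, then $K^j_{L'}$ and $\Omega^j$ agree at $v$. So we may assume $v\in L$, and we only have to consider the family $\LL_v$ of the members containing $v$. This family is smaller than $\LL$, so by induction it has an adapted basis. Take the corresponding coordinates, and let $\sigma(L')$ be the set of indices of the basis vectors in $L'$. The form $\eta$ is a linear combination of constant forms $dx_I$, and $dx_I\in K^j_{L'}$ if and only if $I\not\subseteq\sigma(L')$. Let $dx_I$ occur in $\eta$. If $I\not\subseteq\sigma(L)$, then $dx_I\in K^j_L$. Suppose instead that $I\subseteq\sigma(L)$, and let $L'\in\LL_v$ with $L'\not\supseteq L$. Then $\eta$ vanishes on $L\cap L'\subsetneq L$, so $I\not\subseteq\sigma(L)\cap\sigma(L')$. Hence $dx_I\in K^j_{L'}$ for all these $L'$. In both cases $dx_I$ lies in the localization of $K$.

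So the class of $\eta$ in $\Omega^j/K$ is supported on $\Lambda$, whose dimension is less than $j$. By Corollary \ref{nosmall} we have $\eta\in K$. Since $\eta$ has degree $j$, we can write $\eta=\eta_1+\eta_2$ with constant forms, where $\eta_1$ vanishes on $L$ and $\eta_2$ vanishes on all $L'\not\supseteq L$. Let $v_1,\ldots,v_i$ be the basis of $\Lambda$ dual to $z_1,\ldots,z_i$. We have $y=\eta(-,v_1,\ldots,v_i)$, because $y$ vanishes on $\Lambda$. All the members of $\LL$ contain $\Lambda$, so the linear forms $y_a=\eta_a(-,v_1,\ldots,v_i)$, for $a=1,2$, are as required.
\end{proof}

\begin{thm}\label{main}
Let $\kk$ be an algebraically closed field, and let $f$ be an endomorphism of $\PP^{n-1}_\kk$ given by forms of degree $q\geq2$, with $q\neq0$ in $\kk$. There are homogeneous coordinates in which every closed set that is totally invariant under some iterate of $f$ is defined by square-free monomials.
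\end{thm}
\begin{proof}
Let $\mathcal E$ be the family of the irreducible closed sets which are totally invariant under some iterate. By the beginning of this section, it is enough to deal with the members of $\mathcal E$. They are linear by Theorem \ref{linear}. Finitely many of them are totally invariant under a common iterate, so by Proposition \ref{basis} they are coordinate subspaces in a common system of coordinates. In particular, every finite subfamily of $\mathcal E$ has at most $2^n$ members. So $\mathcal E$ is finite, and we conclude.
\end{proof}

Conversely, every union of coordinate subspaces is totally invariant under the map $x_i\mapsto x_i^q$. This map also attains the following bounds.

\begin{cor}\label{count}
Under the assumptions of Theorem \ref{main}, $f$ has at most $\binom{n}{m+1}$ irreducible totally invariant subvarieties of dimension $m$. In particular, an endomorphism of $\PP^2_\CC$ which is not an automorphism has at most three totally invariant points.
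\end{cor}

\begin{os}
Theorem \ref{main} shows how far \cite[Lemma 2.1]{Va} can reach in characteristic $0$ with maps of the kind considered here. If $\aa$ is homogeneous and the ideals $\phi^r(\aa)R$ form a descending chain cofinal with the powers of $\aa$, then $\sqrt\aa$ is totally invariant. So $\sqrt\aa$ is a monomial ideal after a linear change of variables, and we are in the monomial setting of \cite[Corollary 2.4]{Va}. By a theorem of Lyubeznik \cite{Ly}, the cohomological dimension $\cd(R,\aa)$ is then the projective dimension of $R/\sqrt\aa$.
\end{os}

\begin{es}\label{wild}
Let $\kk$ have characteristic $p$, and let $f$ be given by the forms
\[x_1^p-x_1x_n^{p-1},\ \ldots,\ x_{n-1}^p-x_{n-1}x_n^{p-1},\ x_n^p.\]
This map is separable, since it is \'etale where $x_n\neq0$. The hyperplane $x_n=0$ is totally invariant, and on it $f$ raises the coordinates to the $p$th power. So every subvariety of this hyperplane which is defined over $\mathbb F_p$ is totally invariant. For $n\geq4$, Theorem \ref{linear} fails for $f$.
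\end{es}

\section{Smooth ambient varieties}

In this section we work over $\CC$. An endomorphism $f$ of a projective variety is \emph{polarized} if $f^*\mathcal A\cong\mathcal A^{q}$ for an ample line bundle $\mathcal A$ and some $q\geq2$. It is then finite and surjective, and it has degree $q^s$ on every irreducible subvariety of dimension $s$ which it maps to itself. The grading is no longer available, so we replace Lemma \ref{split} by two local statements.

Let $\bar X$ be a normal projective variety of dimension $m\geq1$, and let $\pi:\tilde X\to\bar X$ be a projective resolution. We set $\G=\pi_*\omega_{\tilde X}$. This sheaf of rational $m$-forms does not depend on $\pi$. It contains the K\"ahler $m$-forms modulo torsion, and it is preserved by pull-back under finite surjective maps. The proof of the first lemma uses the complex of Skoda's theorem, see \cite[\S9.6]{La}.

\begin{lem}\label{skoda}
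Let $z\in\bar X$ be a closed point. If $\G_z$ is generated by forms $dh_1\wedge\cdots\wedge dh_m$ with $h_i\in\O_{\bar X,z}$, then $\bar X$ is smooth at $z$.
\end{lem}
\begin{proof}
We work over $\O_{\bar X,z}$, with maximal ideal $\nn$. Choose $\pi$ such that $\nn\O_{\tilde X}=\O(-E)$ is invertible. Let $y=y_1,\ldots,y_m$ generate a reduction of $\nn$, so that they generate $\O(-E)$. Put $G=\G_z$ and $G_l=\pi_*\omega_{\tilde X}(-lE)_z$. As $-E$ is $\pi$-nef, the sheaves $\omega_{\tilde X}(-lE)$ with $l\geq0$ have no higher direct images \cite[Corollary 2.68]{KM}. So the Koszul complex of $y$ on $\tilde X$ gives an exact sequence
\[0\to G_0\to G_1^{\oplus m}\to\cdots\to G_{m-1}^{\oplus m}\to G_m\to0.\]
We may take the $h_i$ in $\nn$. Along a component of $E$ of multiplicity $a$, the form $dh_1\wedge\cdots\wedge dh_m$ then vanishes to order at least $ma-1\geq(m-1)a$. Hence $G_0=\cdots=G_{m-1}=G$. The exact sequence now says that $y$ is a $G$-regular sequence and that $(y)G=G_m$. In particular $\nn G\subseteq(y)G$.

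Let $A$ be the completion of $\O_{\bar X,z}$ and $B=\CC[[y]]\subseteq A$. The module $G$ is maximal Cohen--Macaulay and agrees with the canonical module in codimension one, so it is the canonical module. Therefore $\hat G$ is a free $B$-module and $A\cong\Hom_B(\hat G,B)$. Then $A/(y)A$ is the dual of $G/(y)G$, so it is killed by $\nn$. Thus $\nn=(y)$.
\end{proof}

\begin{lem}\label{grow}
Let $g:\bar X\to\bar X$ be finite and surjective. Let $Z\subsetneq\bar X$ be an irreducible closed set whose generic point is its own only preimage, and assume $\deg(g|_Z)<\deg g$. Let $D\subseteq\tilde X$ be a prime divisor with $\pi(D)=Z$, and let $\xi$ be a section of $\G$ near the generic point of $Z$. Then $\ord_D((g^r)^*\xi)$ tends to infinity with $r$.
\end{lem}
\begin{proof}
Let $\kk_0\subseteq\CC$ be a countable algebraically closed field over which all the data are defined. Choose a complex point $p\in D$ which is generic over $\kk_0$, and set $z=\pi(p)$. Both $z$ and $g(z)$ are generic points of $Z$ over $\kk_0$, so $g(z)=\sigma(z)$ for some automorphism $\sigma$ of $\CC$ over $\kk_0$. This automorphism commutes with $g$, and it induces semilinear isomorphisms between the completed local rings at conjugate points. Let $(A,\nn)$ be the completed local ring of $\bar X$ at $z$. We get a $\sigma$-semilinear endomorphism $\psi=g^*\circ\sigma$ of $A$, with $\psi^r=(g^r)^*\circ\sigma^r$.

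The map $\psi$ is not surjective on $\nn/\nn^2$. Otherwise $g$ would be unramified at $z$, and so at the generic point of $Z$. The fibre of $g$ over that point would have length $\deg(g|_Z)$, whereas by Nakayama's lemma its length is at least $\deg g$.

Since $\sigma$ is bijective, Fitting's lemma splits each $\nn/\nn^l$ into a part where $\psi$ is nilpotent and a part where it is bijective. The transition maps are surjective on both parts, and the nilpotent part of $\nn/\nn^2$ is not zero. So there is a nonzero $h\in\nn$ such that $\psi^r(h)\to0$ in the $\nn$-adic topology.

The ring $A$ is a domain, because $\bar X$ is normal. So $h$ is a nonzero function on the integral, regular and excellent scheme $\tilde X\times_{\bar X}\Spec A$. By upper semicontinuity, its order at the points of $\pi^{-1}(z)$ is bounded by some $\mu$. By conjugation, $\mu$ also bounds the order of $\sigma^r(h)$ at the points over $g^r(z)$.

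The rational map $g_r=\pi^{-1}\circ g^r\circ\pi$ is defined at $p$, since its indeterminacy locus has codimension at least two and is defined over $\kk_0$. Let $c_r$ be the order of its Jacobian along $D$. By genericity, this is also the order of the Jacobian at $p$. For a nonzero formal function $u$ at $g_r(p)$, Cramer's rule gives
\[\ord_p(g_r^*u)\leq c_r+1+\ord_p(g_r^*\partial u)\]
for each partial derivative $\partial$ in local coordinates. If $u$ is not a unit, some $\partial u$ has order $\ord(u)-1$. By induction, $\ord_p(g_r^*u)\leq(c_r+1)\ord(u)$. Taking $u=\pi^*\sigma^r(h)$, we find
\[\ord_p(\pi^*\psi^r(h))\leq(c_r+1)\mu,\]
so $c_r\to\infty$. Finally, $\xi$ is regular at $g_r(p)$, which lies over a generic point of $Z$. Hence $\ord_D((g^r)^*\xi)\geq c_r$.
\end{proof}

\begin{thm}\label{smooth}
Let $f$ be a polarized endomorphism of a smooth complex projective variety $Y$. Let $X\subseteq Y$ be a reduced closed subscheme of pure dimension $m\geq 1$ such that $f^{-1}(X)=X$ as sets, and let $\nu:\bar X\to X$ be its normalization. Then $\bar X$ is smooth, and for every $x\in X$ the natural map
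\[\textstyle\bigwedge^mT^*_xY\longrightarrow\bigoplus_{z\in\nu^{-1}(x)}\bigwedge^mT^*_z\bar X\]
is surjective. In particular all the analytic branches of $X$ are smooth, and if $X$ is a divisor then it has normal crossings.
\end{thm}
\begin{proof}
Passing to an iterate, we may assume that each component of $X$ is totally invariant. Define $\G$ on each component of $\bar X$ as above, and let $\N\subseteq\nu_*\G$ be the image of $\Omega^m_Y$. It suffices to prove that $\N=\nu_*\G$. Indeed, $\bar X$ is then smooth by Lemma \ref{skoda}, so $\Omega^m_Y\to\nu_*\omega_{\bar X}$ is surjective, and the statement follows. Let $\Sigma$ be the support of $\nu_*\G/\N$, which has dimension less than $m$. Suppose that $\Sigma\neq\emptyset$, and let $Z$ be a component of it.

Let $S=\O_{Y,Z}$ and $T=(f_*\O_Y)_Z$, which is free over $S$. We claim that, for $\xi\in(\nu_*\G)_Z$ and $t\in T$,
\begin{equation}\label{descent}
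t\,f^*\xi\in(f_*\N)_Z\quad\Longrightarrow\quad\tr(t)\,\xi\in\N_Z.
\end{equation}
Write $t\,f^*\xi$ as the restriction of some $\eta\in\Omega^m_T$. Let $\pp\subseteq S$ be the prime of a component of $X$ containing $Z$. By total invariance, only one prime $\qq$ of $T$ lies over $\pp$, namely the prime of the same component. By Proposition \ref{trace},
\[\Tr_{T/S}(\eta)|_\pp=\ell_\qq\,\tr_{\kappa(\qq)/\kappa(\pp)}(t|_\qq)\,\xi|_\pp=\tr(t)|_\pp\,\xi|_\pp.\]
So $\tr(t)\xi$ is the restriction of $\Tr_{T/S}(\eta)$, which proves \eqref{descent}. The same holds for the iterates of $f$.

Next we show that $f^{-1}(Z)\subseteq\Sigma$. The maximal ideals of $T$ correspond to the components of $f^{-1}(Z)$. Suppose that one of these components, say $Z'$, is not contained in $\Sigma$. By the Chinese remainder theorem there is $t\in T$ which kills $(f_*(\nu_*\G/\N))_Z$, is $1$ on $Z'$ and is $0$ on the other components. By Proposition \ref{trace} (2), $\tr(t)$ is congruent to a positive integer modulo the maximal ideal of $S$, so it is a unit. Then \eqref{descent} gives $(\nu_*\G)_Z=\N_Z$, a contradiction.

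As $Z$ was arbitrary, $f^{-1}(\Sigma)\subseteq\Sigma$. The descending chain $f^{-r}(\Sigma)$ stabilizes and $f$ is surjective, so $f^{-1}(\Sigma)=\Sigma$. Passing again to an iterate, we may assume $f^{-1}(Z)=Z$. Let $g$ be the lift of $f$ to $\bar X$. The finite set of the points of $\bar X$ over the generic point of $Z$ is its own preimage under $g$. So $g$ permutes it, and we may assume that $g$ fixes each of its points. On the closure of each of them $g$ has degree $q^{\dim Z}<q^m$, so Lemma \ref{grow} applies.

Let $I\subseteq\O_X$ be the ideal of $Z$, and choose $\pi$ such that $I\O_{\tilde X}=\O(-E)$ is invertible. The module $\bigoplus_l(\nu\pi)_*\omega_{\tilde X}(-lE)$ is finite over the Rees algebra of $I$, and $(\nu_*\G/\N)_Z$ has finite length. Hence for some $l$ we have
\[\bigl((\nu\pi)_*\omega_{\tilde X}(-lE)\bigr)_Z\subseteq\N_Z.\]
Let $\xi\in(\nu_*\G)_Z$. Applying Lemma \ref{grow} to the components of $E$ which dominate $Z$, we see that $(f^r)^*\xi$ lies in the left-hand side for large $r$. By \eqref{descent} for $f^r$, with $t=1$, we get $\xi\in\N_Z$. So $(\nu_*\G)_Z=\N_Z$, contradicting the choice of $Z$.
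\end{proof}

The smoothness of $Y$ is needed in Theorem \ref{smooth}, as the following example shows.

\begin{es}
Let $Y\subseteq\PP^3$ be the cone $x_1x_2=x_3^2$ with vertex $(0:0:0:1)$, and let $f$ raise the coordinates to the $q$th power. Then $Y\times\{0\}$ is a totally invariant divisor for the product of $f$ with the $q$th power map on $Y\times\PP^1$. This divisor is normal and singular.
\end{es}

\end{document}
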